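\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\FF}{\mathbb F}\newcommand{\KK}{\mathbb K}
\newcommand{\U}{\mathcal U}\newcommand{\V}{\mathcal V}
\newcommand{\C}{\mathcal C}\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\BD}{BD}

\title{A local-global principle for the\\ partition regularity of diagonal equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
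\maketitle

\begin{abstract}
We characterize the partition regular equations $P_1(x_1)+\dots+P_s(x_s)=0$,
for arbitrary integer polynomials $P_i$, provided that each relevant degree
occurs sufficiently often. The criterion is decidable: a refinement of Rado's
condition must hold at infinity and, for every prime $p$, at a $p$-adic root of
$P_1+\dots+P_s$. We also extend the theorem of Di Nasso and Luperi Baglini on
Rado polynomials to every degree, prove a conjecture of Prendiville, and disprove
one of Barrett, Lupini and Moreira.
\end{abstract}

\section*{Introduction}

An equation is \emph{partition regular} (PR) if every finite coloring of
$\N=\{1,2,\dots\}$ admits a monochromatic solution. It is \emph{non-trivially} PR
if the solution can be taken non-constant, and \emph{injectively} PR if its entries
can be taken pairwise distinct. R.~Rado \cite{R} proved that $c_1x_1+\dots+c_sx_s=0$,
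with nonzero integer coefficients, is PR exactly when some nonempty set of the $c_i$
has sum zero. M.~Di Nasso and L.~Luperi Baglini extended both implications
\cite[Theorems 2.7, 2.8 and 3.10]{DL}.

\smallskip\noindent\textbf{Di Nasso--Luperi Baglini Theorem.}
\emph{{\rm(i)} If some nonempty set of the $c_i$ has sum zero and $Q(0)=0$, then
$c_1x_1+\dots+c_sx_s+Q(y_1,\dots,y_n)=0$ is PR.}

\emph{{\rm(ii)} If all $P_i(0)=0$ and $P_1(x_1)+\dots+P_s(x_s)=0$ is non-trivially PR,
then the leading coefficients of some of the $P_i$, all of one degree, have sum zero.}

\smallskip
Their Open Problem 1 asks for a converse of (ii), at least for monomials.

In 2017, J.~Moreira \cite{M} proved that $\sum a_ix_i^2=x_0$ is PR when $\sum a_i=0$.
J.~M.~Barrett, M.~Lupini and Moreira \cite{BLM} sharpened the necessary conditions to a
maximal and a minimal Rado condition. They conjectured that these suffice whenever there
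are infinitely many solutions and the polynomial restricts to a nonzero linear form on the
diagonal. Further necessary conditions are found in \cite{LV}.

On the positive side, S.~Chow, S.~Lindqvist and S.~Prendiville \cite{CLP} showed that
Rado's criterion governs $\sum c_ix_i^d=0$ in $(1+o(1))d\log d$ variables. Prendiville \cite{P}
classified the equations in which a diagonal quadratic form equals a linear form, except for
$a(x_1^2-x_2^2)=by^2+cz$, which he conjectured to be PR. He also remarked that his method
adapts to diagonal forms of other degrees in many variables. The result closest to ours is due to
J.~Chapman and Chow \cite{CC}.

\smallskip\noindent\textbf{Chapman--Chow Theorem.}
\emph{Let $P$ have degree $d\ge2$ and let $s\ge s_1(d)$, where $s_1(2)=5$ and
$s_1(d)=(1+o(1))d^2$. Then $a_1P(x_1)+\dots+a_sP(x_s)=b$ is non-trivially PR if and only if
some nonempty set of the $a_i$ has sum zero and $b=m\sum a_i$ for an integer $m$ such that
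$P-m$ has a root modulo every positive integer.}

\smallskip
In this paper we treat the general equation
\[
\tag{E} P_1(x_1)+\dots+P_s(x_s)=0,
\]
where the $P_i\in\Z[x]$ are non-constant and otherwise arbitrary. Two new features appear.
The variables that cancel at infinity need not be those that cancel at a prime, and the
terms left over by a cancellation can create an obstruction.

Write $P_J=\sum_{i\in J}P_i$ and $F=P_1+\dots+P_s$. For non-constant $P$, let $\ord_rP$ be the
multiplicity of $r$ as a root of $P-P(r)$, and let $\ord_\infty P=-\deg P$. Constants have order
$+\infty$ everywhere. We say that \emph{Rado's condition holds at $r$} if there are a nonempty
set of indices $J$ and an integer $k$ such that:
\begin{itemize}
\item $\ord_rP_i=k$ for all $i\in J$, and $\ord_rP_J>k$;
\item either $P_J$ is constant, or $k\le\ord_rP_j\le\ord_rP_J$ for some $j\notin J$.
\end{itemize}
Put $s_0(1)=3$, $s_0(2)=5$, and $s_0(d)=d^2+d+3$ for $d\ge3$. Our hypothesis on the number
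of variables is the following.
\begin{itemize}
\item[(H)] If the leading coefficients of some of the $P_i$ of degree $d$ have sum zero, then
at least $s_0(d)$ of the $P_i$ have degree $d$.
\end{itemize}

\begin{mainthm}\label{A}
Under {\rm(H)}, the following are equivalent:
\begin{enumerate}
\item {\rm(E)} is non-trivially PR;
\item {\rm(E)} is injectively PR;
\item Rado's condition holds at $\infty$ and, for every prime $p$, at some root $r\in\Z_p$ of $F$.
\end{enumerate}
The implication $(1)\Rightarrow(3)$ does not need {\rm(H)}.
\end{mainthm}

Condition (3) is decidable. It always holds if $F=0$: take the indices of top degree at $\infty$,
and all indices at a point where no $P_i'$ vanishes. If $F\ne0$, the roots at which Rado's condition
holds are those of a computable factor of $F$, and one can decide whether a polynomial has a root
in every $\Z_p$ \cite{BB}. For $d\ge3$, our $s_0(d)$ is larger than the bounds known for the special
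equations of \cite{CLP,CC}.

Next we extend (i) to all degrees.

\begin{mainthm}\label{B}
Let $s\ge s_0(d)$, let $c_1,\dots,c_s$ be nonzero integers of which some nonempty set has sum zero,
and let $Q\in\Z[y_1,\dots,y_n]$ satisfy $Q(0)=0$. Then
$c_1x_1^d+\dots+c_sx_s^d+Q(y_1,\dots,y_n)=0$ is injectively PR.
\end{mainthm}

Finally, we settle the case that Prendiville left open.

\begin{mainthm}\label{C}
Let $a,c$ be nonzero integers and let $Q\in\Z[y]$ be non-constant with $Q(0)=0$. Then
$a(x_1^2-x_2^2)=cz+Q(y)$ is non-trivially PR.
\end{mainthm}

The special case $x_1^2-x_2^2=z+y^2$ also follows from \cite[Theorem 1.13]{P} and the recently
announced proof of Hindman's sums and products conjecture \cite{O}.

For sufficiency (Section~\ref{suff}) we replace a coloring by a measurable model on a compact
group, and then treat the primes and the point $\infty$ one at a time by weak limits. The use of
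restriction estimates follows \cite{CLP,P,CC}, and the models are limit forms of arithmetic
regularity, as in \cite{G,Sz}. For necessity (Section~\ref{nec}) we use the $u$-equivalence
technique of \cite{DL}.

\section{Preliminary definitions and results}

\subsection{$u$-equivalence and ultrafilter limits}

We work in a $\mathfrak c^+$-saturated nonstandard universe and use Loeb measures and liftings
freely. We write $a\asymp b$ when $a/b$ is finite and not infinitesimal. Two hypernaturals are
\emph{$u$-equivalent}, $\xi\sim\xi'$, if they lie in the same sets ${}^*A$ with $A\subseteq\N$.
A non-trivially PR equation has a solution in infinite $u$-equivalent hypernaturals
\cite[Corollary 3.3]{DL}. If $\xi\sim\xi'$ and $h$ is standard, then:
\begin{itemize}
\item[(U1)] $h(\xi)\approx h(\xi')$ whenever $h$ takes values in a compact metric space;
\item[(U2)] if $h>0$ and $h(\xi)\asymp h(\xi')$, then $h(\xi)/h(\xi')\approx1$.
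\end{itemize}
For (U2), apply (U1) to $c\log h$ modulo $1$, for all real $c$.

Suppose all neighborhoods of a point $0$ have positive measure. An \emph{ultrafilter at $0$} is an
ultrafilter $\U$ of the measure algebra that contains them. A measurable map $\Phi$ into a weakly
compact subset of a Hilbert space has a weak limit $\lim_\U\Phi$, and the preimage of each weak
neighborhood of the limit belongs to $\U$. We write $z\to\U$ when $z$ is drawn uniformly from sets
of positive measure contained in smaller and smaller members of $\U$. Then $z\to0$, and
$\E\,\Phi(z)\to\lim_\U\Phi$ weakly.

\subsection{Exponential sums}

Write $e(\alpha)=e^{2\pi i\alpha}$. Put $\mu_1=2$, $\mu_2=9/2$, and $\mu_d=d^2+d+2$ for $d\ge3$,
so that $s_0(d)>\mu_d\ge2d$. We use three known estimates.
\begin{itemize}
\item[(W1)] If $|\E_{x\le N}\,e(\sum_{m=1}^D\alpha_mx^m)|\ge\tau$, then some positive integer
$q\le C$ has $\|q\alpha_m\|\le CN^{-m}$ for all $m$, where $C=C(D,\tau)$
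\cite[Proposition 4.3]{GT}.
\item[(W2)] If $\gcd(a_1,\dots,a_D,q)=1$, then
$|\E_{x\bmod q}\,e(\sum_{m=1}^Da_mx^m/q)|\le C_Dq^{-1/(2D)}$ \cite[Theorem 7.1]{V}.
\item[(W3)] If $P\in\Z[x]$ has degree $d$ and $|f|\le1$, then
$\int_\T|\E_{x\le N}f(x)e(\alpha P(x))|^{\mu_d}\,d\alpha\le C_PN^{-d}$.
\end{itemize}
For $d=1$, (W3) is Parseval's identity. For $d=2$, complete the square and use Bourgain's
restriction theorem for squares \cite{Bo}. For $d\ge3$ put $n=\mu_d/2$. By Vinogradov's mean value
theorem \cite{BDG,W}, each system $\sum_{i\le n}(x_i^m-y_i^m)=h_m$ $(1\le m\le d)$ has
$O(N^{2n-d(d+1)/2})$ solutions in $[1,N]$. Only $O(N^{d(d-1)/2})$ vectors $h$ are compatible with
$\sum_i(P(x_i)-P(y_i))=0$, and (W3) follows by orthogonality.

\subsection{Colorings of profinite groups}

From here until Theorem~\ref{A} is proved, assume (H) and (3). Let $d$ be the degree of the
polynomials in a set that gives Rado's condition at $\infty$, and let $I$ be the set of all
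indices of degree $d$. Fix $0<\epsilon<1$ with $(1-\epsilon)|I|\ge\mu_d$, and fix the number $R$ of
colors.

For a set $S$ of primes, let $Y=Y_S=\prod_{p\in S}\Z_p$, with dual $\widehat Y\subseteq\Q/\Z$.
A \emph{coloring} of $Y$ is a measurable map $\phi=(\phi^1,\dots,\phi^R):Y\to[0,1]^R$ with
$\sum_c\phi^c=1$. The colorings form a weakly compact convex subset $\C$ of $L^2$. For
$\eta=(\alpha,c)\in\widehat Y\times\{1,\dots,R\}$, put
$\F_i\phi(\eta)=\int\phi^c(y)e(\alpha P_i(y))\,dy$. Then
\begin{equation}\label{restr}
\sum_\eta|\F_i\phi(\eta)|^{\mu_{\deg P_i}}\le C,
\end{equation}
with $C$ independent of $S$ and $\phi$. Indeed, for locally constant $\phi$, apply (W3) to the
corresponding periodic function, integrate over arcs of length a small multiple of
$N^{-\deg P_i}$ around finitely many $\alpha$, and let $N\to\infty$. The general case follows by
approximation.

By H\"older's inequality, the series
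\[
\Lambda(\phi_1,\dots,\phi_s)=\sum_\eta\prod_i\F_i\phi_i(\eta)
\]
converges absolutely, and for each $i$ the terms with $|\F_i\phi_i(\eta)|<\tau$ contribute
$O(\tau^\epsilon)$. So $\Lambda$ is norm continuous. It is nonnegative, being the density at $0$ of
$\sum P_i(y_i)$ weighted by $\sum_c\prod_i\phi_i^c(y_i)$. We abbreviate
$\Lambda(\phi)=\Lambda(\phi,\dots,\phi)$, and call $Y$ \emph{Ramsey} if $\Lambda(\phi)>0$ for all $\phi$.

We also allow $Y$ to be the Loeb space of ${}^*Y_S$, with frequencies in ${}^*\widehat Y_S$.
By lifting, all of the above remains true, and $\Lambda$ is the standard part of its internal
version. We call $S$ \emph{uniform} if $\inf_\phi\Lambda(\phi)>0$ on $Y_S$. This holds exactly when the
Loeb space of ${}^*Y_S$ is Ramsey.

\subsection{Counting with random pairs}\label{pairs}

Let $A$ be a second countable locally compact abelian group. A \emph{pair} in $A$ is a random
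element $(a,\phi)$ of $A\times\C$, with $\phi$ Bochner measurable. It is \emph{regular} if $a$ has a
bounded density. When placed in position $i$, it has the transform
\[
T_i(\theta,\eta)=\E\,\theta(a)\F_i\phi(\eta)\qquad(\theta\in\widehat A).
\]
Convergence of pairs means uniform convergence of the transforms on compact sets.

Put $M_i(\eta)=(\E|\F_i\phi(\eta)|^2)^{1/2}$. Then $|T_i|\le M_i\le1$, and Plancherel's theorem gives
$\int|T_i|^2d\theta\le CM_i^2$ for a regular pair. By Jensen's inequality, $M_i$ satisfies
\eqref{restr}. Hence $M_i$ vanishes at infinity, and
\begin{equation}\label{Msum}
\sum_\eta\prod_iM_i(\eta)^{1-\epsilon}\le C.
\end{equation}
So, for independent pairs $(a_i,\phi_i)$ of which two are regular, the measure
$U\mapsto\E[\Lambda(\phi_1,\dots,\phi_s)1_U(\sum a_i)]$ on $A$ has the continuous density
\[
\Delta(\delta)=\int_{\widehat A}\sum_\eta\overline{\theta(\delta)}\prod_iT_i(\theta,\eta)\,d\theta.
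\]
We call $\Delta(0)$ the \emph{count} of the pairs.

\begin{lem}\label{cont}
Let the pairs vary, two of them staying regular with a common bound. Then $\Delta(\delta)$ is
jointly continuous in $\delta$ and the pairs, provided that either
\begin{itemize}
\item[(a)] those two pairs are held fixed, or
\item[(b)] a third pair $(a_j,\phi_j)$, with $a_j$ absolutely continuous, is held fixed.
\end{itemize}
\end{lem}

\begin{proof}
It suffices to make the contribution from outside a compact set uniformly small. Say the regular
pairs are the first two. In (a), the decay of $M_1$ and \eqref{Msum} handle large $\eta$, and for
each $\eta$ the fixed integrable function $|T_1T_2|$ handles large $\theta$. In (b), $T_j$ vanishes at
infinity, by the Riemann--Lebesgue lemma and the decay of $M_j$. Outside a compact set we thus have
$|T_j|\le\tau^\epsilon M_j^{1-\epsilon}$, and \eqref{Msum} applies.
\end{proof}

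For $A=0$, part (b) says that $\Lambda$ is jointly weakly continuous once one argument is fixed.

\begin{lem}\label{stein}
Let the $b_i$ be at least two automorphisms of $A$ with $\sum b_i=0$, and let the $\gamma_i$ be
independent with the same bounded density $h$. Then $\sum b_i\gamma_i$ has a continuous density,
which is positive at $0$.
\end{lem}

\begin{proof}
A convolution of two or more bounded densities is continuous. Up to a constant, its value at $0$
is the integral of $\int\prod_ih(\gamma+\delta_i)\,d\gamma$ over the group of solutions of
$\sum b_i\delta_i=0$ with $\delta_1=0$. The inner integral is nonnegative, continuous in $\delta$, and
positive at $\delta=0$.
\end{proof}

\section{Sufficient conditions for PR}\label{suff}

\subsection{Local models}

Fix either the point $\infty$, or a prime $p$ and a root $r\in\Z_p$ of $F$. Fix also a set $J$ that
gives Rado's condition there. We treat the two settings together.

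\emph{At infinity.} Let $\FF=\R$, $\KK=\Q$, $\psi=e$, and $Y=\prod_p\Z_p$. Let $f$ be the extension
to ${}^*\N$ of an $R$-coloring of $\N$, viewed as a vector of indicator functions. A \emph{scale} is an
infinite integer $\lambda$. Let $\Omega_\lambda=\{1,\dots,\lambda\}$, and let $y\in Y$ be the image of
$x\in\Omega_\lambda$. Since $\Q/\Z$ is divisible, it has a complement $\Gamma$ in ${}^*\T$ that contains
the infinitesimals. This $\Gamma$ is a $\Q$-vector space. Let $\Gamma_m$ consist of the infinitesimals
$\theta$ with $\theta\lambda^m$ finite.

\emph{At $p$.} Let $\FF=\Q_p$, $\KK=\Q(r)$, and let $\psi$ be the standard character with kernel $\Z_p$.
Let $Y$ be the Loeb space of ${}^*Y_S$, where $p\notin S$, and let $f$ be an internal coloring of
${}^*\Z_p\times{}^*Y_S$. We let $x$ stand for the point $r+x$ of ${}^*\Z_p$. A \emph{scale} is a nonzero
infinitesimal $\lambda\in{}^*\Z_p$, and $\Omega_\lambda=\lambda\,{}^*\Z_p\times{}^*Y_S$, with coordinates
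$(x,y)$. Let $\Gamma={}^*\Q_p$, and let $\Gamma_m$ consist of the $\theta$ with $\theta\lambda^m$ finite.

In both settings $\Omega_\lambda$ carries its Loeb probability measure. The variable $t=\st(x/\lambda)$
is uniform on $B=[0,1]$ or $B=\Z_p$, and independent of $y$. With $D=\max\deg P_i$, write
\[
P_i=a_{i,0}+\sum_{m=1}^Da_{i,m}(x^m-\zeta_m),\qquad\text{where }\sum_ia_{i,0}=0.
\]
At $p$ this is the Taylor expansion, with $\zeta_m=0$. At infinity suitable rationals $\zeta_m$ exist
because, by (3), $F$ is not a nonzero constant.

Say that $m$ is \emph{lighter} than $m'$ if $\lambda^m/\lambda^{m'}$ is infinitesimal. Let
$k_i=|\ord P_i|$, and from now on let $k$ be the common value of the $k_i$ on $J$. An index $i$ is
\emph{dominant} if $k_i=k$. It is \emph{active} if it is dominant or $k_i$ is lighter than $k$, and
\emph{passive} otherwise. For active $i$ put $b_i=a_{i,k}$, which is nonzero exactly when $i$ is dominant.
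If there are active indices $j\notin J$, let $\ell$ be the heaviest of their $k_j$. Rado's condition
then reads as follows:
\begin{quote}
$\sum_{i\in J}b_i=0$; no non-constant term of $P_J$ is heavier than $x^\ell$; and $P_J$ is constant if
$\ell$ is undefined.
\end{quote}

Starting from any scale $\lambda_1$, put $\lambda_{n+1}=\lfloor\log\lambda_n\rfloor$ at infinity and
$\lambda_{n+1}=\lambda_n^{D+1}$ at $p$. Then $\lambda_{n'}^m/\lambda_n^k$ is infinitesimal whenever $n'>n$
and $m\ge1$. On each $\Omega_{\lambda_n}$, take the conditional expectation of $f$ given $t$, $y$ and all
the functions $\st\psi(\theta x^m)$ with $\theta\in\Gamma$. It involves only countably many $\theta$. Fix a
countable $\KK$-subspace $\Theta\subseteq\Gamma$ that contains them for every $n$. Let $K$ be the compact
dual of $\Theta$, and let $\pi(a)\in K$ be the character $\theta\mapsto\st\psi(\theta a)$. At infinity,
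rational multiples of $\theta$ are taken in $\Gamma$.

Now fix $\lambda=\lambda_n$. Let $K_m\subseteq K$ be the annihilator of $\Theta\cap\Gamma_m$. Extend
$\theta\mapsto\st(\theta\lambda^m)$ from $\Theta\cap\Gamma_m$ to a $\KK$-linear map $\rho_m:\Theta\to\FF$.
Choose $\rho_k$ to vanish on a complement $\Theta'$ of $\Theta\cap\Gamma_k$. Define $\iota_m:\FF\to K$ by
$\iota_m(u)(\theta)=\psi(u\rho_m(\theta))$, and put
\[
z_m=\pi(x^m-\zeta_m),\qquad g_m=z_m-\iota_m(t^m)\in K_m,
\]
\[
z=(t,g_1,\dots,g_D)\in Z=B\times K_1\times\dots\times K_D.
\]
Notice that $z_m\in K_{m'}$ whenever $m$ is lighter than $m'$.

\begin{lem}\label{model}
The variable $z$ is uniform on $Z$ and independent of $y$.
\end{lem}

\begin{proof}
Let $\theta_1,\dots,\theta_D\in\Gamma$, with $\theta_m\notin\Gamma_m$ for some $m$. We claim that
\begin{equation}\label{weyl}
\E\,u(t)\chi(y)\st\psi\Big(\sum_m\theta_mx^m\Big)=0
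\end{equation}
for all bounded measurable $u$ and $\chi$. It is enough to take $u(t)=\psi(\beta t)$ and, at infinity, to
take $\chi$ a character. Then \eqref{weyl} follows from (W1) at infinity and from (W2) at $p$. So every
nontrivial character of $\prod K_m$ has conditional mean zero given $(t,y)$.
\end{proof}

Thus the conditional expectation of $f$ is a measurable map $Z\to\C$, which we also call $f$.

Let $A=\FF\times K_k$, whose dual is $\FF\times\Theta'$. For active $i$ define $L_i:Z\to A$ by
\[
L_i(z)=\Big(b_it^k,\ b_ig_k+\sum_{m\ne k}a_{i,m}z_m\Big).
\]
For passive $i$ we take $z$ in the model of a later scale, and put
$L_i(z)=(0,\sum_ma_{i,m}z_m)\in A$. In both cases, the character $(\beta,\theta)$ of $A$ takes on $L_i(z)$
the value
\begin{equation}\label{char}
\st\psi\big((\beta\lambda^{-k}+\theta)(P_i(x)-a_{i,0})\big).
\end{equation}

A \emph{weight} is a bounded probability density $\sigma$ on $Z$ that vanishes near $t=0$. Drawing $z$ from
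$\sigma$ gives the pair $(L_i(z),f(z))$, which is regular if $i$ is dominant. We lift $\sigma$ to a
bounded nonnegative internal function of $x$ that also vanishes near $t=0$.

Given weights $\sigma_1,\dots,\sigma_s$, put
\[
S_i(\alpha,c)=\E\,\sigma_if^c\,e(\alpha P_i),\qquad
\mathcal N=|\lambda|^k\sum_c\int\prod_iS_i(\alpha,c)\,d\alpha.
\]
Here $\alpha$ runs over ${}^*\T$ at infinity. At $p$ it runs over ${}^*\Q_p\times{}^*\widehat Y_S$, and
$e(\alpha P_i)$ denotes the product of the two characters. By Fourier inversion,
$\mathcal N/|\lambda|^k$ is the weighted proportion (at $p$, the weighted density) of monochromatic
solutions of (E).

\begin{lem}\label{transfer}
If at least three indices are dominant, then $\st\mathcal N$ is the count of the pairs given by the weights.
\end{lem}

\begin{proof}
Fix a dominant index $i_0$ and a color. For some finite $\mu$ we have
\[
|\lambda|^k\int|S_{i_0}|^\mu\le C,\qquad
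|\lambda|^k\int|S_{i_0}|^{1-\epsilon}\prod_{i\ne i_0}|S_i|\le C.
\]
At infinity this follows from (W3) and H\"older's inequality, since the dominant indices are those of $I$.
At $p$, for dominant $i$, the variable $(P_i(x)-a_{i,0})/\lambda^k$ has bounded density under $\sigma_i$.
So the estimates of Section~\ref{pairs} apply internally, with Plancherel's theorem used for two
dominant indices other than $i_0$.

By the second bound, the region $|S_{i_0}|<\tau$ contributes $O(\tau^\epsilon)$ to $\mathcal N$. The function
$|S_{i_0}|$ is Lipschitz at scale $|\lambda|^{-k}$. So, by the first bound, the remaining region is covered by
finitely many balls of radius $|\lambda|^{-k}$.

Write the center of such a ball as $\theta+\alpha_0$, where $\theta\in\Gamma$ and $\alpha_0$ is a frequency of $Y$.
Then $\theta\in\Theta+\Gamma_k$. Otherwise $S_{i_0}$ would be infinitesimal there, by the choice of $\Theta$ and by
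\eqref{weyl} applied to the coefficient of $x^k$.

Hence the region lies in finitely many disjoint sets
$\{\beta\lambda^{-k}+\theta+\alpha_0:|\beta|\le M\}$, with $\theta\in\Theta'$ and $M$ standard. On these sets the
integrand is S-continuous in $\beta$. By \eqref{char} and $\sum a_{i,0}=0$, its standard part is
$\prod_iT_i$. The rest of the integral defining the count is also $O(\tau^\epsilon)$. Let $\tau\to0$.
\end{proof}

\subsection{The local step}

\begin{prop}\label{local}
Suppose $Y$ is Ramsey and at least three indices are dominant. Then there are weights, on a scale
$\lambda_n$ for the active indices and on a later scale for the passive ones, whose pairs have positive count.
\end{prop}

\begin{proof}
For each scale we define a group $G$ and a continuous homomorphism $\jmath:G\to K_k\subseteq A$ that
commutes with the scalars of $\KK$. There are three cases.
\begin{itemize}
\item[(I)] If $\ell=k$, let $G=K_k$ and let $\jmath$ be the identity.
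\item[(II)] If $\ell$ is lighter than $k$, let $G=\FF\times K_\ell$ and $\jmath(u,h)=\iota_\ell(u)+h$.
\item[(III)] If $\ell$ is undefined, let $G=0$.
\end{itemize}
In case (II), for active $i\notin J$, the map $L_i$ lifts through $\jmath$ to
\[
\widetilde L_i(z)=\Big(a_{i,\ell}t^\ell,\ a_{i,\ell}g_\ell+\sum_{m\ne\ell}a_{i,m}z_m\Big)\in G,
\]
which has an absolutely continuous law when $k_i=\ell$. By Rado's condition, $L_J=\sum_{i\in J}L_i$ also lifts,
in all three cases, to a map $\widetilde L_J:Z\to G$. All these lifts are continuous, vanish at $0$, and do not
involve $g_k$.

Let $z+\gamma$ be the result of adding $\jmath(\gamma)$ to the coordinate $g_k$ of $z$. This action of $G$
preserves the measure of $Z$, and $L_i(z+\gamma)=L_i(z)+\jmath(b_i\gamma)$ for active $i$. Fix a compact
neighborhood $G_0$ of $0$ in $G$, and ultrafilters $\U$ on $Z$ and $\V$ on $G_0$, both at $0$. Define the weak limits
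\[
\bar f=\lim_\U f(z+\,\cdot\,)\in L^2(G_0\times Y),\qquad \phi_n=\lim_\V\bar f(\gamma)\in\C .
\]
Let $\phi$ be a weak cluster point of the sequence $(\phi_n)$.

Suppose $z$ and $\gamma$ are independent and uniform on sets of positive measure, with $z$ staying away from $t=0$.
Then the law of $z+\gamma$ is a weight. For active $i$, the definitions give
\begin{equation}\label{approx}
(L_i(z+\gamma),f(z+\gamma))\xrightarrow{\ z\to\U\ }(b_i\gamma,\bar f(\gamma))
\xrightarrow{\ \gamma\to\V\ }(0,\phi_n).
\end{equation}
This holds in $A$ after applying $\jmath$. In case (II) it also holds in $G$ for $i\notin J$, with
$\widetilde L_i$ in place of $L_i$. Likewise, for passive $i$ and $n'>n$, the pair $(0,\phi_{n'})$ is a limit of
pairs given by weights on the scale $\lambda_{n'}$.

We first assume $J\ne\{1,\dots,s\}$.

\smallskip
\emph{Step 1: choosing the scale.} There is an $n$ such that $\Lambda$ is positive when the active positions hold
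$\phi_n$ and the passive positions hold $\phi$. If there are passive indices, this follows from $\Lambda(\phi)>0$ and
Lemma~\ref{cont}(b). Otherwise any $n$ works, since $Y$ is Ramsey. Fix $n$, and give the passive indices the pair
$(0,\phi)$.

\smallskip
\emph{Step 2: counting in $G$.} By Lemma~\ref{cont}(b), there is $E\in\V$ such that $\Lambda$ stays above a positive
constant when the positions $i\in J$ hold any $\bar f(\gamma_i)$ with $\gamma_i\in E$. From now on let the $\gamma_i$
$(i\in J)$ be independent and uniform on $E$. Give these indices the pairs $(b_i\gamma_i,\bar f(\gamma_i))$, and give the
other active indices the pair $(0,\phi_n)$. By Lemma~\ref{stein}, the count in $G$ is positive.

By \eqref{approx} and Lemma~\ref{cont}(a), the count stays positive when the active pairs outside $J$ are replaced by
suitable pairs
\[
(b_i\gamma,\bar f(\gamma))\ \text{ in case (I)},\qquad
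(\widetilde L_i(z+\gamma),f(z+\gamma))\ \text{ in case (II)}.
\]
Now some pair outside $J$ is absolutely continuous in $G$. In cases (I) and (II) take an index with $k_i=\ell$, and in
case (III) take any passive index.

\smallskip
\emph{Step 3: weights for $J$.} Keep the pairs outside $J$ fixed. For a tuple $\mathbf z=(z^{(i)})_{i\in J}$ in $Z$, let
$\Delta_{\mathbf z}$ be the density on $G$ obtained by giving $i\in J$ the pair $(b_i\gamma_i,f(z^{(i)}+\gamma_i))$.
By Lemma~\ref{cont}(b), there are $\tau>0$, a set $E_1\in\U$ and a relatively compact open neighborhood $V$ of $0$ in $G$
such that $\Delta_{\mathbf z}\ge\tau$ on $V$ whenever all $z^{(i)}\in E_1$. Shrink $E_1$ to a set of positive measure that
stays away from $t=0$ and satisfies $-\widetilde L_J(E_1)\subseteq V$.

Draw the $z^{(i)}$ independently and uniformly from $E_1$, and let $\Psi$ be the continuous density of
$\sum_{i\in J}L_i(z^{(i)})$ on $A$. Give $i\in J$ the weight that is the law of $z^{(i)}+\gamma_i$, and send the other pairs
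to $A$ by $\jmath$. Conditioning on $\mathbf z$ shows that the count in $A$ is at least
\[
\tau\int_V\Psi(-\jmath(\delta))\,d\delta.
\]
So it is positive provided that $\Psi(L_J(z))>0$ for some $z\in E_1$.

To find such a point, write $z=(w,g_k)$ and $L_i(z)=(b_it^k,\,b_ig_k+\kappa_i(w))$, with $\kappa_i$ continuous. Let
$h_w\in L^2(K_k)$ be the indicator of the fiber of $E_1$ over $w$. Choose $w_0$ with $h_{w_0}\ne0$ such that
$(w_0,h_{w_0})$ lies in the support of the law of $(w,h_w)$, for the norm topology. This is possible by separability.

By Lemma~\ref{stein}, the convolution of the images of $h_{w_0}$ under the maps $b_i$ $(i\in J)$ is positive near $0$.
By the choice of $w_0$, there is a set $W$ of positive measure with two properties. This convolution stays bounded below
near $0$ when its factors are replaced by any $h_{w_i}$ with $w_i\in W$. Moreover, each $\kappa_i$ is as close as we please
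to $\kappa_i(w_0)$ on $W$. Hence, given $w_i\in W$, the second coordinate of $\sum_{i\in J}L_i(z^{(i)})$ has density bounded
below near $\sum_{i\in J}\kappa_i(w_0)$.

By Lemma~\ref{stein} again, the first coordinate $\sum b_it_i^k$ has positive density near $0$ when the $w_i$ range over $W$.
Therefore $\Psi$ is positive at $(0,\sum_{i\in J}\kappa_i(w_0))$. This is the value of $L_J$ on the fiber of $E_1$ over $w_0$.

\smallskip
\emph{Step 4: the remaining weights.} Keep the pairs of $J$ fixed and apply Lemma~\ref{cont}(a) in $A$. In case (I), use
\eqref{approx} to replace the active pairs outside $J$ by pairs given by weights. In case (II) they are already of this kind.
Finally, replace the passive pairs $(0,\phi)$ by $(0,\phi_{n'})$ for a suitable $n'>n$, and then by pairs given by weights on
that scale. The count stays positive.

\smallskip
If $J=\{1,\dots,s\}$, then $G=0$. Take any scale, and a set $E_1$ of positive measure on which $f$ is so close in norm to a
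single coloring that $\Lambda(f(z^{(1)}),\dots,f(z^{(s)}))$ is bounded below for $z^{(i)}\in E_1$. This is possible because $Y$ is
Ramsey and $\Lambda$ is norm continuous. The rest of Step 3 then applies.
\end{proof}

\subsection{Large primes, and primes with two dominant indices}

\begin{lem}\label{large}
For some $p_0$, the set of primes larger than $p_0$ is uniform.
\end{lem}

\begin{proof}
Otherwise, by transfer, there are an infinite $p_0$ and an internal coloring $f$ of $\prod_{p>p_0}\Z_p$ with $\Lambda(f)\approx0$.
The internal dual $\Gamma$ of this group is a $\Q$-vector space. Define $\Theta$, $K$ and $z_m=\pi(y^m-\zeta_m)$ as at infinity,
but without the variable $t$ and with a one-point space $Y$. By (W2), the $z_m$ are independent and uniform on $K$.

Repeat the proof of Lemma~\ref{transfer}, with \eqref{restr} in place of (W3) and single frequencies in place of balls. It shows that
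$\st\Lambda(f)$ is the count in $K$ of the pairs $(L_i(z),f(z))$, where $L_i(z)=\sum_{m\ge1}a_{i,m}z_m$ and $z$ is uniform on $K^D$.
It is therefore enough to get a positive count with some bounded densities for $z$.

Write $z=(w,g)$ with $g=z_d$, and put $b_i=a_{i,d}$. Let $J$ give Rado's condition at $\infty$. Take an ultrafilter $\U$ at $w=0$, and
let $\bar f=\lim_\U f(w,\cdot)$. For some color $c$, the set $E=\{\bar f^c\ge1/R\}$ meets every neighborhood of $0$ in positive measure.
Draw $g_i$ uniformly from $E$ if $i\in J$, and from the part of $E$ very close to $0$ otherwise. By Lemma~\ref{stein}, the pairs
$(b_ig_i,\bar f(g_i))$ have positive count.

Letting $w\to\U$, we replace these pairs one at a time by $(L_i(w,g_i),f(w,g_i))$. At least three pairs are regular throughout, so
Lemma~\ref{cont}(a) keeps the count positive. This contradicts $\Lambda(f)\approx0$.
\end{proof}

\begin{lem}\label{two}
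Let $Y_S$ be Ramsey and $p\notin S$. Suppose Rado's condition holds at a root $r\in\Z_p$ of $F$ with exactly two dominant indices.
Then $Y_{S\cup\{p\}}$ is Ramsey.
\end{lem}

\begin{proof}
Put $Q_i(x)=P_i(r+x)-P_i(r)$, $J=\{1,2\}$ and $Q=Q_1+Q_2$. If $Q=0$, let $J'=J$. Otherwise we may take $J'=\{1,2,3\}$, where
$k<k_3=\ell\le\ord_0Q$. We have $s\ge4$, since for $s=3$ hypothesis (H) makes all the $P_i$ linear.

Work in a ball around $0$ where no $Q_i'$ has a nonzero root. Call a measurable set \emph{good} if it carries independent variables
$x_i$ $(i\in J')$, with bounded densities vanishing near $0$, such that $\sum_{i\in J'}Q_i(x_i)$ has positive density at $0$.

\smallskip
\emph{Claim. Every finite measurable partition of a neighborhood of $0$ has a good piece.}

\smallskip
Granting this, the complements of the sets that are not good, together with the neighborhoods of $0$, generate a proper filter of the
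measure algebra. So there is an ultrafilter $\U$ at $0$ all of whose members are good.

View a coloring of $\Z_p\times Y_S$ as a map $x\mapsto f(x)\in\C$, and let $\phi=\lim_\U f$. Since $\Lambda(\phi)>0$, Lemma~\ref{cont}(b)
gives $E\in\U$ such that $\Lambda$ is bounded below when the positions in $J'$ hold elements of $f(E)$ and the others hold $\phi$. As $E$ is
good, we get a positive count in $\Q_p$ from pairs $(Q_i(x_i),f(x_i))$ for $i\in J'$ and $(0,\phi)$ elsewhere. By Lemma~\ref{cont}(a), we may
replace the latter by $(Q_i(x),f(x))$ with $x\to\U$. All the densities are bounded, so the coloring has $\Lambda>0$ on $Y_{S\cup\{p\}}$.

\smallskip
If $Q=0$, the Claim follows from Lemma~\ref{stein}. Suppose $Q\ne0$, and let the partition have $R'$ pieces. Form its model at a scale
$\lambda$, with a one-point space $Y$. For $|\delta|\le|\lambda|^\ell$ put $u=\st(\delta/\lambda^\ell)$ and
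\[
\varpi(\delta)=(u,\pi(\delta)-\iota_\ell(u))\in G_0=\Z_p\times K_\ell.
\]
The map $\varpi$ is additive, and it pulls back the characters of $G_0$ to the functions $\st\psi(\alpha\delta)$ with
$\alpha\in\Theta+\Gamma_\ell$.

Let $(V_n)$ be a decreasing basis of neighborhoods of $0$ in $K$, each defined by finitely many frequencies. For $\tau_n\to0$ fast enough, the sets
\[
E_n=\{|t|=\tau_n,\ z_m\in V_n\text{ for all }m\ge\ell\}
\]
have positive measure. Both $\varpi(Q(x))$ and $\varpi(Q_3(x))$ tend to $0$ uniformly on $E_n$.

On $\{|t|=\tau_n\}$ the value $|Q_1'|=|Q_2'|$ is constant. Cut this set into balls of radius
$\varrho=|\lambda|^\ell/|Q_1'|\asymp|\lambda|^{\ell-k+1}$, and pick a point $x_b$ in each ball $b$. As $\varrho/|\lambda|$ is infinitesimal,
$Q_1$ and $Q_2$ map each $b$ onto a ball of radius $|\lambda|^\ell$, preserving normalized measure. So $\varpi(Q_i(x)-Q_i(x_b))$ is uniform on $G_0$
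for $x\in b$ and $i=1,2$. We show that, on almost every ball, it is also independent of $E_n$.

On $\{|t|=\tau_n\}$, the set $E_n$ is determined by the phases $\psi(\xi(x))$, where $\xi$ ranges over a finitely generated group of polynomials
$\sum_{m\ge\ell}\theta_mx^m$. Call any polynomial $\sum\theta_mx^m$ \emph{steep} if some $\theta_m\lambda^{m-k+\ell}$ is infinite.
\begin{itemize}
\item The derivative of a steep polynomial has size infinitely larger than $1/\varrho$, except at finitely many values of $t$. By (W2), its phase has
infinitesimal mean on almost every ball.
\item The $\xi$ that are not steep form a finitely generated subgroup, so their numbers $\theta_m\lambda^{m-k+\ell}$ have a common finite bound. Since $m>k$,
their phases are constant on every ball once $\tau_n$ is small enough.
\item The polynomial $\xi+\alpha Q_i$ is steep if $\alpha\lambda^\ell$ is infinite, because of its term in $x^k$. Otherwise it is steep exactly when $\xi$ is.
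\end{itemize}
In each case $\E_b\,\psi(\xi+\alpha Q_i)\approx\E_b\,\psi(\xi)\cdot\E_b\,\psi(\alpha Q_i)$ for almost every $b$. Only countably many characters are involved, so the
independence follows.

Passing to a subsequence, choose a piece $X$ of the partition and balls $b_n$ on which this independence holds, such that ${}^*X\cap E_n$ has positive measure, $E_n$ has
positive measure in $b_n$, and ${}^*X$ fills at least $1/R'$ of $E_n\cap b_n$. For $x$ uniform on ${}^*X\cap E_n\cap b_n$, the variables
\[
\varpi(Q_1(x)-Q_1(x_{b_n}))\quad\text{and}\quad\varpi(Q_2(x)+Q_1(x_{b_n}))
\]
have densities $h_n,h_n'\le R'$, by independence. Their sum is $\varpi(Q(x))$, which tends to $0$. So, along a subsequence, $h_n\to h$ and $h_n'\to h(-\,\cdot\,)$ weakly.

The convolution $h*h(-\,\cdot\,)$ is positive near $0$. Let $\nu$ be the law of $\varpi(Q_3(x))$ for $x$ uniform on ${}^*X\cap E_{n'}$. If $n'$ is large, then
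$h*h(-\,\cdot\,)*\nu$ is positive at $0$. Fix such an $n'$. The measure $\nu$ is absolutely continuous, so $\widehat\nu$ vanishes at infinity. Since $h_n$ and $h_n'$ are
bounded in $L^2$, it follows that $(h_n*h_n'*\nu)(0)>0$ for some $n$.

Now repeat the proof of Lemma~\ref{transfer} for these three variables, with $i_0=3$ and with $\lambda^\ell$ in place of $\lambda^k$. It shows that
$Q_1(x_1)+Q_2(x_2)+Q_3(x_3)$ has positive internal density at $0$, for suitable bounded weights on ${}^*X$ that vanish near $0$. By transfer, $X$ is good.
\end{proof}

\subsection{The main results}

\begin{proof}[Proof of $(3)\Rightarrow(2)$ in Theorem~\ref{A}]
Start with the uniform set of Lemma~\ref{large}. For each $p\le p_0$, choose a root and a set $J$ as in (3).

First add, one at a time, the primes with at least three dominant indices. Each addition preserves uniformity. Indeed, suppose $S$ is uniform and $f$ is an internal
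coloring of ${}^*Y_{S\cup\{p\}}$ with $\Lambda(f)\approx0$. Choose the scale $\lambda_1$ so that $|\lambda_1|^m>\Lambda(f)$ for all standard $m$. By Proposition~\ref{local}
and Lemma~\ref{transfer}, there are weights for which $\mathcal N$ is not infinitesimal. The weights are bounded, and they live on balls whose measures are standard powers of
$|\lambda_1|$. So $\Lambda(f)\ge|\lambda_1|^m$ for some standard $m$, a contradiction.

Then add the remaining primes by Lemma~\ref{two}. We conclude that $\prod_p\Z_p$ is Ramsey.

Now apply Proposition~\ref{local} and Lemma~\ref{transfer} at infinity. They give weights for which $\mathcal N$ is not infinitesimal. It remains to see that the solutions
with $x_i=x_j$, for fixed $i\ne j$, contribute infinitesimally. We condition on $x_i,x_j$ and bound the remaining probability by (W3) and H\"older's inequality.
\begin{itemize}
\item If $i,j\notin I$, then $x_i=x_j$ has infinitesimal probability, and the conditional probability of (E) is $O(\lambda^{-d})$.
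\item Otherwise $x_i=x_j$ has probability $O(1/\lambda)$. The conditional probability of (E) is $o(\lambda^{1-d})$, because $d(|I|-2)/\mu_d>d-1$.
\end{itemize}
So there is a monochromatic solution in ${}^*\N$ with distinct entries, and by transfer there is one in $\N$.
\end{proof}

A \emph{polynomial Bohr set} is a set $\{n\in\N:\|\theta n^m\|<\tau\text{ for }\theta\in\Xi,\ 1\le m\le m_0\}$, with $\Xi\subset\R$ finite. The same definition in $\Z$,
with $m_0=1$, gives the \emph{linear} Bohr sets. It is classical that polynomial Bohr sets are nonempty. By compactness, for each of them there is an $M$ such that every
$x\in\N$ has a multiple $ux$ in it with $u\le M$.

\begin{proof}[Proof of Theorem~\ref{B}]
The equation $\sum c_ix_i^d=0$ satisfies (H) and (3), with $r=0$. So the preceding proof applies to it. Insert a factor $e(-\alpha n)$, with $n\in\Z$ standard, in the integral
for a color that contributes non-infinitesimally to $\mathcal N$. By the proof of Lemma~\ref{transfer}, the integral changes little if $\|\alpha n\|$ is small at finitely many
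points $\alpha$. Thus every finite coloring has a class $X$ with the following property:
\begin{quote}
every $n$ in some linear Bohr set equals $\sum c_ix_i^d$, with distinct infinite $x_i\in{}^*X$.
\end{quote}

Given a coloring, choose a polynomial Bohr set $B_0$ that meets only those classes which meet every polynomial Bohr set. Recolor $x$ by the least $u$ with $ux\in B_0$, together
with the old color of $ux$. This is a finite coloring. Take a new class $X'$ with the property above. Then $uX'\subseteq X\cap B_0$ for some $u$ and some old class $X$. So $X$
meets every polynomial Bohr set, and therefore does so infinitely often. Also $X$ has the property above, since a dilate of a linear Bohr set contains a linear Bohr set. Let $B_1$
be the linear Bohr set obtained for $X$.

Write $Q=\sum_jQ_j(y_1,\dots,y_j)$, with $y_j$ dividing $Q_j$. Choose distinct $y_1,\dots,y_n\in X$ in turn, each in a polynomial Bohr set that makes $\|\theta Q_j\|$ small for the
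frequencies $\theta$ of $B_1$. Then $-Q(y)\in B_1$, and transfer gives an injective solution in $X$.
\end{proof}

The next proof runs Moreira's color-focusing argument \cite{M} inside a polynomial Bohr set. We write $\BD$ for upper Banach density.

\begin{proof}[Proof of Theorem~\ref{C}]
Call a color class $X$ \emph{recurrent} if $\BD(X\cap B')>0$ for every polynomial Bohr set $B'$. Choose a polynomial Bohr set $B_0$, with data $\Xi,m_0,\tau$, such that
$\BD(X\cap B_0)=0$ for every class that is not recurrent. Put $u=c/(4a)$.

The powers $(x+\nu h)^{2m}$, $0\le\nu\le2m$, span the binary forms of degree $2m$. So for $m\le m_0$ there are identities
\begin{equation}\label{ident}
(xh)^m=\frac1M\sum_{\nu=0}^{2m}c_{m,\nu}(x+\nu h)^{2m},\qquad\sum_\nu c_{m,\nu}=0,
\end{equation}
with integers $M$ and $c_{m,\nu}$.

We construct monochromatic sets $E_0,E_1,\dots$ of positive Banach density and integers $h_1,h_2,\dots$, starting from any such set $E_0$. Given $E_j$, pass to a subset of positive
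Banach density on which every $\theta n^{2m}/M$ $(\theta\in\Xi,\ m\le m_0)$ is nearly constant modulo $1$. By the multiple recurrence theorem \cite{Fu}, there are $h_{j+1}\in\N$ and a
set $D_j$ of positive Banach density such that, for $x\in D_j$, this subset contains
\[
x+\nu h_{j+1}\quad(0\le\nu\le2m_0),\qquad x\pm u(h_{i+1}\cdots h_j)^2h_{j+1}\quad(0\le i\le j).
\]
By \eqref{ident}, $h_{j+1}D_j\subseteq B_0$. Let $E_{j+1}$ be a monochromatic subset of $h_{j+1}D_j$ of positive Banach density. Note that $E_{j+1}\subseteq h_{j+1}E_j$.

For some $i\le j$, the sets $E_i$ and $E=E_{j+1}$ lie in the same class $X$. This class is recurrent, because $E\subseteq B_0$. Put $g=h_{i+1}\cdots h_j$ and $h=gh_{j+1}$, so that
$E_j\subseteq gE_i$. Every $z'\in E$ has the form $hx$ with $gx\in D_j$. Then $g(x\pm uh)\in E_j$, so $x_1=x+uh$ and $x_2=x-uh$ are distinct elements of $X$, and
$a(x_1^2-x_2^2)=cz'$. It remains to find $y\in X$ with $Q(y)\in c(E-E)$.

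Furstenberg's correspondence principle \cite{Fu} and Herglotz's theorem give a finite positive measure $\sigma$ on $\T$ such that $\sigma(\{0\})>0$, $\widehat\sigma$ is real, and
$\widehat\sigma(n)>0$ implies $n\in c(E-E)$. The atoms of $\sigma$ contribute at least $\sigma(\{0\})/2$ to $\widehat\sigma(Q(y))$ for all $y$ in some polynomial Bohr set $B'$.

Let $\sigma'$ be the continuous part of $\sigma$. Then $\sigma'\otimes\sigma'$ gives no mass to $\{\alpha-\beta\in\Q\}$. By (W1), the mean of $|\widehat{\sigma'}(Q(y))|^2$ over long
intervals therefore tends to $0$ uniformly. Since $\BD(X\cap B')>0$, some $y\in X\cap B'$ has $\widehat\sigma(Q(y))>0$.
\end{proof}

\begin{ex}
Under (H), the equation $\sum c_ix_i^{d_i}=0$ is injectively PR if and only if some nonempty set of coefficients with a common exponent has sum zero. Indeed, such a set gives Rado's
condition at $\infty$ and at $r=0$. This answers the monomial part of \cite[Open Problem 1]{DL} positively in many variables.
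\end{ex}

\begin{ex}
The equation
\[
x_1^2-x_2^2+3x_3^2+9x_4^2+27x_5^2+9x_1+27x_2+x_3-x_4+3x_5=0
\]
is injectively PR, although no $P_J$ with $J\ne\emptyset$ is constant. Take $J=\{1,2\}$ at infinity and $J=\{3,4\}$ at the root $0$.
\end{ex}

\section{Necessary conditions for PR}\label{nec}

In this section nothing is assumed about the number of variables.

\begin{thm}\label{necthm}
If {\rm(E)} has a solution in infinite hypernaturals $\xi_1\sim\dots\sim\xi_s$, then condition $(3)$ holds.
\end{thm}

This gives $(1)\Rightarrow(3)$. Since $(2)\Rightarrow(1)$ is clear, it completes the proof of Theorem~\ref{A}.

\begin{proof}
We treat a prime $p$ and the point $\infty$ together.
\begin{itemize}
\item At $p$, by (U1), the $\xi_i$ have a common standard part $r\in\Z_p$, and $F(r)=0$. Put $x_i=\xi_i-r\ne0$, $\lambda_i=|x_i|_p$ and $Q_i(x)=P_i(r+x)-P_i(r)$.
\item At infinity put $x_i=\xi_i$, $\lambda_i=1/\xi_i$ and $Q_i=P_i-P_i(0)$.
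\end{itemize}
Let $k_i$ now be the signed order of $P_i$. Then $\lambda_i$ is infinitesimal and $|Q_i(x_i)|\asymp\lambda_i^{k_i}$. The sum $\sum Q_i(x_i)$ is zero at $p$ and finite at infinity.

Choose $i_0$ with $\lambda_{i_0}^{k_{i_0}}$ maximal, and write $\lambda=\lambda_{i_0}$, $k=k_{i_0}$, $x=x_{i_0}$. Put
\[
J'=\{i:\lambda_i\asymp\lambda\},\qquad J=\{i\in J':k_i=k\}.
\]
For $i\in J'$ we have $k_i\ge k$ and $x_i/x\approx1$. The latter follows from (U2) and, at $p$, from (U1) applied to the unit part of $\xi-r$.

Let $k'\ge k$ be an integer of the same sign as $k$. We claim that
\begin{equation}\label{size}
\text{if }\lambda_j^{k_j}/\lambda^{k'}\text{ is not infinitesimal, then }k\le k_j\le k'.
\end{equation}
Indeed, the hypothesis and maximality put $k_j\log\lambda_j/\log\lambda$ in $[k,k']$, up to an infinitesimal. So $\log\lambda_j\asymp\log\lambda$. By (U2) their ratio is infinitely close
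to $1$, which proves \eqref{size}.

Taking $k'=k$ shows that $\lambda_j^{k_j}/\lambda^k$ is infinitesimal for every $j\notin J$. Dividing the equation by $x^{|k|}$ and taking standard parts gives $\ord P_J>k$.

Suppose now that $P_J$ has finite order $k'$, and that no $j\notin J$ has $k\le k_j\le k'$. Then $P_{J'}$ also has order $k'$. By \eqref{size}, the terms outside $J'$ are
$o(\lambda^{k'})$, and hence
\begin{equation}\label{small}
\sum_{i\in J'}Q_i(x_i)=o(\lambda^{k'}).
\end{equation}
Define $\theta(\xi)=p^{-k'v_p(\xi-r)}$ at $p$, and $\theta(\xi)=2^{k'\lfloor\log_2\xi\rfloor}$ at infinity. By (U2), this function takes the same value $\theta$ at all $\xi_i$ with $i\in J'$,
and $|\theta|\asymp\lambda^{-k'}$.

Let $\psi$ be the standard character of $\FF=\Q_p$ or $\R$, and let $c\in\FF$. By (U1),
$\psi(c\theta Q_i(x_i))\approx\psi(c\theta Q_i(x))$ for $i\in J'$. Multiplying these relations and using \eqref{small}, we get
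\[
\psi\Big(c\,\theta\sum_{i\in J'}Q_i(x)\Big)\approx1\qquad\text{for every }c\in\FF.
\]
But $\theta\sum_{i\in J'}Q_i(x)$ has a nonzero standard part, so this fails for some $c$. Therefore $J$ gives Rado's condition.
\end{proof}

\begin{ex}
The equation $x^2+y^2-2z^2+x-y+z=0$ is not PR. It has no constant solution in $\N$. At infinity the only candidate for $J$ is the set of all three indices, and then $P_J(w)=w$ is not constant.

For $y=1$ the equation becomes $2(2x+1)^2-(4z-1)^2=1$, a Pell equation with infinitely many solutions in $\N$, starting with $x=z=2$. The quadratic coefficients have sum zero, so the converse
of (ii) in the Introduction fails. The coefficients of $x$ and $y$ also have sum zero, so both the maximal and the minimal Rado condition of \cite{BLM} hold. Hence the conjecture in Section 2 of that
paper is false.
\end{ex}

\section{Final remarks and open questions}

Hypothesis (H) cannot be replaced by a lower bound on the total number of variables. For every $n$, the equation
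\[
x_1^3-x_2^3=y_1+\dots+y_n
\]
satisfies (3) and has solutions in $\N$. In any solution $x_1^2/n\le\max y_i\le x_1^3$. By (U2) applied to $\log$, there is no solution in infinite $u$-equivalent numbers, so the equation is not PR.
(Compare the restrictions on Fermat--Catalan equations in \cite{LV}.) Thus the monomial part of \cite[Open Problem 1]{DL} has a negative answer in general.

The values $s_0(d)$ enter only through (W3). Any exponent $\mu_d\ge2d$ for which that estimate holds gives Theorems~\ref{A} and~\ref{B} with $s_0(d)=\lfloor\mu_d\rfloor+1$. The method cannot go below
$2d+1$ variables. In particular it does not decide the Pythagorean equation, for which monochromatic pairs are known to exist \cite{FKM}.

\bigskip\noindent\textbf{Open Problem 1.}
\emph{What is the least $s_0(d)$ for which Theorem~\ref{A} holds?}

\bigskip
Our models rely on the variables being separated. It is natural to ask whether the principle itself does.

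\bigskip\noindent\textbf{Open Problem 2.}
\emph{For a polynomial equation whose top-degree form is nonsingular and has sufficiently many variables, is partition regularity decided by conditions at infinity and at the individual primes?}

\end{document}
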